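# Finite-time blow-up for the unforced SQG and generalized SQG equations in the borderline well-posedness space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta\in[1,2)$ we construct a compactly supported datum in $B^{\beta+1}_{2,1}(\mathbb R^2)$, smooth away from one point, whose classical solution of the inviscid generalized SQG equation blows up in finite time. The equation is locally well posed in this space. There is no force and no boundary, and the SQG equation ($\beta=1$) is included.

## 1. Introduction

We study
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\Lambda^{\beta-2}\theta,\qquad x\in\mathbb R^2,\quad 1\le\beta<2, \tag{1}$$
where $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Whether classical finite-energy solutions can break down has been open since Constantin, Majda and Tabak [1].

The equation is locally well posed in
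$$X=B^{\beta+1}_{2,1}(\mathbb R^2).$$
See [2] for $\beta=1$, [3, Remark 1.1] for $\beta>1$, and Proposition 2 below. For solutions in $X$, both $\theta$ and $u$ are $C^1$. In slightly larger spaces, such as $H^2$ for SQG, the equation is ill posed [4, 5].

**Previous results.** To my knowledge, every known blow-up result for this family in a well-posedness class uses a boundary, a force, or infinite energy.

* On the half-plane, for velocities smoother than SQG, blow-up is known for patches [6, 7] and for smooth data [8, 9]. Zlatoš [8] covers $0<\beta\le1/2$.
* Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [10] proved blow-up in the Sobolev well-posedness regime for generalized SQG with an external force.
* Infinite-energy singular solutions arise from one-dimensional reductions [11, 12].

For unforced SQG without boundary, He and Kiselev [13] obtained solutions that either blow up or grow in infinite time. The recent unforced blow-up theorems for Euler [14] and the porous medium equation [15] do not cover (1).

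**Theorem.** *Let $1\le\beta<2$. There is a compactly supported $\theta_0\in X$, smooth outside one point, whose maximal solution $\theta\in C([0,T_*);X)$ of (1) has $0<T_*\le1$ and*
$$\int_0^{T_*}\big\||\xi|^\beta\hat\theta(t)\big\|_{L^1}\,dt=\infty,\qquad \lim_{t\uparrow T_*}\|\theta(t)\|_X=\infty .$$
*For SQG one also has $\int_0^{T_*}\|\nabla u\|_{L^\infty}dt=\infty$.*

The datum has borderline regularity. I do not prove blow-up from $C^\infty$ data, or from $H^s$ data with $s>\beta+1$.

**Method.** Jolly, Kumar and Martinez [3] modify the flux by a term that vanishes on solutions, so that the linearized equation keeps the commutator structure. They use this to prove continuity of the flow map at borderline regularity. We extend their device to a frame stretched by an arbitrary factor $\Gamma$, with constant $\Gamma^\beta$. This lets us glue solutions at separated scales, pull a thin filament back to time zero, and pass to the limit in $X$.

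We follow one particle and its stretch $\Gamma(t)$. A tiny blob placed at the particle is drawn into an unstable filament. For a large parameter $\lambda$, the instability changes $\log\Gamma$ by $\lambda^{-1/100}$, while the blob has $X$-norm only $O(\lambda^{-1/4})$. Nesting such blobs makes $\Gamma(1)$ infinite at finite total cost.

Layer cascades are due to Córdoba, Martínez-Zoroa and Zheng [16]. A cascade of filament instabilities was observed numerically by Scott and Dritschel [17]. Our profile is a version of Rayleigh's unstable strip, and our analytic norms are the generator functions of Grenier and Nguyen [18].

Constants may depend on $\beta$. "Odd" means odd in the second variable, and "the axis" is $\{x_2=0\}$. We write $\{f,g\}=\nabla^\perp f\cdot\nabla g$.

## 2. The modified flux in a stretched frame

For a positive continuous function $\Gamma(t)$, let $A=A_\Gamma$ be the multiplier with symbol
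$$a(\xi)=(\Gamma^{-2}\xi_1^2+\Gamma^2\xi_2^2)^{(\beta-2)/2}.$$
Consider
$$\partial_t\Theta+\{A_\Gamma\Theta,\Theta\}=0. \tag{$E_\Gamma$}$$
Equation (1) is $(E_1)$. Put $\Gamma_*=\max(\Gamma,\Gamma^{-1})$ and $\|f\|_W=\||\xi|^\beta\hat f\|_{L^1}$. Since $\beta\geq1$,
$$a(\xi)\le\Gamma_*^{\beta}|\xi|^{\beta-2},\qquad \|\nabla\nabla^\perp Af\|_\infty\le C\Gamma_*^\beta\|f\|_W. \tag{2}$$
The divergence of the modified flux of [3] is
$$B(q,f)=\{Aq,f\}-A\{q,f\},\qquad\text{so that}\quad B(f,f)=\{Af,f\}.$$

**Lemma 1.** *For real $q,f$,*
$$\|B(q,f)\|_2\le C\Gamma_*^\beta\|q\|_2\|f\|_W,\qquad |\langle B(q,f),f\rangle|\le C\Gamma_*^\beta\|q\|_W\|f\|_2^2. \tag{3}$$
*If $w(r)>0$ is nondecreasing and $r^{-N}w(r)$ is nonincreasing, then*
$$|\langle w(\Lambda)B(f,f),w(\Lambda)f\rangle|\le C_N\Gamma_*^\beta\|f\|_W\|w(\Lambda)f\|_2^2. \tag{4}$$

*Proof.* Let $|\xi|\le|\xi'|$ and $d=|\xi-\xi'|$. Then $|\xi\wedge\xi'|\le|\xi|d$, and
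$$0\le|\xi|^{\beta-2}-|\xi'|^{\beta-2}\le|\xi|^{\beta-2}\min(1,d/|\xi|)\le|\xi|^{-1}d^{\beta-1}.$$
Applying this after the area-preserving map $\operatorname{diag}(\Gamma^{-1},\Gamma)$ gives, for all $\xi,\xi'$,
$$|\xi\wedge\xi'|\,|a(\xi)-a(\xi')|\le\Gamma_*^\beta|\xi-\xi'|^\beta. \tag{5}$$
Young's inequality gives the first bound in (3). The second follows from the identity $\langle B(q,f),f\rangle=-\frac12\langle B(f,q),f\rangle$.

For (4), symmetrize the trilinear form on $\xi^1+\xi^2+\xi^3=0$. Write $a_i=a(\xi^i)$ and $w_i=w(|\xi^i|)$. The symmetrized symbol is a constant times
$$(\xi^1\wedge\xi^2)\big[(a_1-a_2)(w_2^2-w_3^2)+(a_2-a_3)(w_2^2-w_1^2)\big].$$
We may assume $|\xi^1|\le|\xi^2|\le|\xi^3|$. Then $w_3^2-w_2^2\le C_Nw_2^2|\xi^1|/|\xi^2|$. Use (2) on the first term and (5) on the second. The symbol is at most $C_N\Gamma_*^\beta|\xi^1|^\beta w_2w_3$, and Young's inequality applies. ∎

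Define
$$E_j(f)=\|\min(1,2^{-j}\Lambda)^4f\|_2,\qquad [f]=\sum_{j\in\mathbb Z}2^{j(\beta+1)}E_j(f).$$
We use the equivalent norm $\|f\|_X=\|f\|_2+[f]$. One has $\|f\|_W\le C[f]$, and $H^s\subset X$ for $s>\beta+1$. For dyadic $r$,
$$[r^\beta f(\cdot/r)]=[f]. \tag{6}$$

**Proposition 2.** *Equation $(E_\Gamma)$ is locally well posed in $X$, in both time directions. A solution continues, and keeps any $H^m$ regularity, as long as $\int\|\Theta\|_Wdt$ is finite. If a solution exists on $[0,1]$, then so do the solutions with nearby data, and they depend continuously on the data in $C([0,1];X)$.*

*Proof.* The $L^2$ norm is conserved. By (4),
$$E_j(\Theta(t))\le E_j(\Theta(0))\exp\Big(C\int_0^t\Gamma_*^\beta\|\Theta\|_W\Big) \tag{7}$$
uniformly in $j$, and likewise for $H^m$ norms. The same bounds hold for Fourier–Galerkin approximations. Compactness gives local existence, for a time depending on the $X$-norm, and (7) gives the continuation criterion. Continuity in time in $X$ follows from continuity in $L^2$ and (7), by dominated convergence.

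The difference $D=\tilde\Theta-\Theta$ of two solutions satisfies
$$\partial_tD+B(\tilde\Theta,D)+B(D,\Theta)=0.$$
Thus (3) gives $L^2$ stability and uniqueness.

Finally let $\Theta_n(0)\to\Theta(0)$ in $X$. As long as $\|\Theta_n\|_W\le1+\sup_t\|\Theta\|_W$, we have uniform convergence in $L^2$, and (7) makes the tails of the series $[\Theta_n(t)]$ uniformly small. So the convergence holds in $X$. This closes the bootstrap on $[0,1]$. ∎

## 3. Gluing layers

Oddness is preserved by $(E_\Gamma)$. For an odd solution with velocity $v$, the axis is invariant and $\nabla v$ is diagonal on it. The *stretch* of a particle $Y(t)$ on the axis is
$$\exp\int_0^t\partial_1v_1(t',Y(t'))\,dt'.$$

A **configuration** is an odd datum $\theta_0\in C_c^\infty$ whose solution of (1) exists on $[0,1]$, together with a marked point $x_*$ on the axis near which $\theta_0$ vanishes. Its stretch $\Gamma$ is that of the particle starting at $x_*$.

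A **layer over $\Gamma$** is an odd solution $\Theta\in C([0,1];H^\infty)$ of $(E_\Gamma)$, together with a point $y_*$ on the axis where $\nabla\Theta(0,y_*)=0$. Its *cost* is $[\Theta(0)]$. Its stretch $J$ is that of the particle starting at $y_*$.

**Lemma 3.** *Given a configuration, a layer over its stretch, and $\varrho>0$, there is a configuration $(\tilde\theta_0,\tilde x_*)$ with*
$$\|\tilde\theta_0-\theta_0\|_X\le[\Theta(0)]+\varrho,\qquad\|\log\tilde\Gamma-\log\Gamma-\log J\|_\infty\le\varrho .$$
*Both $\tilde x_*$ and $\operatorname{supp}(\tilde\theta_0-\theta_0)$ lie within distance $\varrho$ of $x_*$.*

*Proof.* We have $\Theta(0,y)=O(|y-y_*|^2)$. Cutting $\Theta(0)$ off in a disc of radius $h$ about $y_*$ therefore changes it by $O(h^{3-s})$ in $H^s$, for $\beta+1<s<3$. We can also cut it off at infinity. By Proposition 2 we may assume that $\Theta(0)\in C_c^\infty$ vanishes near $y_*$.

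For small dyadic $r$ take
$$\tilde\theta_0=\theta_0+r^\beta\Theta\big(0,(x-x_*)/r\big),\qquad\tilde x_*=x_*+ry_*.$$
The norm bound follows from (6). Split the solution as $\theta^o+\theta^i$ by transporting the two summands, and let $u^o,u^i$ be the velocities they induce. Let $x^r(t)$ be the trajectory of $u^o$ from $x_*$, and put $F=\operatorname{diag}(\Gamma,\Gamma^{-1})$. Define
$$\Theta^r(t,y)=r^{-\beta}\theta^i(t,x^r+rFy).$$
Then $\theta^o$ solves $(E_1)$ with the additional drift $u^i$. The function $\Theta^r$ solves $(E_\Gamma)$ with the additional divergence-free drift
$$V^r=F^{-1}\Big(\frac{u^o(x^r+rFy)-u^o(x^r)}r-F'y\Big).$$

Work on the maximal interval where $\|\theta^o-\theta\|_{H^4}+\|\Theta^r-\Theta\|_{H^4}\le1$. There $u^o$ and $u^i$ are Lipschitz uniformly in $r$, and $\|u^i\|_\infty\le Cr$. Hence $\operatorname{supp}\theta^i$ stays within $Cr$ of $x^r$, and at distance at least $c>0$ from $\operatorname{supp}\theta^o$. It follows that $u^i=O(r^{\beta+2})$ in every $C^m$ on $\operatorname{supp}\theta^o$.

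An additional drift $V$ contributes at most $C\|V\|_{C^m(\operatorname{supp}f)}\|f\|_{H^m}^2$ to the $H^m$ energy estimate for $f$. So (4) bounds $\theta^o$ in every $H^m$, while (3) gives $\theta^o\to\theta$ in $L^2$. By interpolation the convergence holds in every $H^m$.

Consequently $V^r\to0$ in $C^m$ on bounded sets, and the same argument gives $\Theta^r\to\Theta$ in every $H^m$. This closes the bootstrap on $[0,1]$. Along the new marked particle, $\partial_1u_1^o\to(\log\Gamma)'$ and $\partial_1u_1^i\to(\log J)'$ uniformly. ∎

The next lemma has no control on the cost. We use it only to start the induction.

**Lemma 4.** *Let $\mathcal S$ be the closure in $C[0,1]$ of the set of functions $\log\Gamma$ given by configurations. Then $\mathcal S$ contains every smooth $w$ with $w(0)=0$ and $w'>0$.*

*Proof.* Clearly $0\in\mathcal S$. Let $f$ be a Schwartz function odd in both variables. For small $h$, the layer with datum $hf$ marked at the origin exists, and the origin stays fixed. Uniformly for bounded $\log\Gamma$,
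$$\log J(t)=h\int_0^tk_f(\log\Gamma)\,dt'+O(h^2),\qquad k_f(w)=-\partial_1\partial_2A_{e^w}f(0).$$
Concentrate $\hat f$ near four symmetric points. This shows that, on any compact interval, the uniform closure of the linear space $\{k_f\}$ contains $(e^{2w}+\sigma e^{-2w})^{(\beta-2)/2}$ for all $\sigma>0$. Differentiating at $\sigma=0$, it contains $e^{(\beta-2)w}e^{-4nw}$ for all $n\ge0$. By Weierstrass it contains every continuous function.

Lemma 3 therefore gives, for each continuous $k$,
$$\operatorname{dist}\Big(w+h\int_0^{\cdot}k(w),\ \mathcal S\Big)=o(h)$$
uniformly for $w$ in bounded subsets of $\mathcal S$. Suppose that $\partial_rw_r=\int_0^\cdot k(r,w_r)$, with $k(r,\cdot)$ uniformly Lipschitz. Then $d(r)=\operatorname{dist}(w_r,\mathcal S)$ has upper right derivative at most $Cd(r)$. So $w_0\in\mathcal S$ implies $w_1\in\mathcal S$.

Taking $k=1$ shows that $t\mapsto t$ belongs to $\mathcal S$. Now take $w_r(t)=(1-r)t+rw(t)$. Define $k(r,w_r(t))=w'(t)-1$, and extend $k(r,\cdot)$ by constants. ∎

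## 4. An unstable filament

In this section $y\in\mathbb R$ and $P_k=(k^2-\partial_y^2)^{(\beta-2)/2}$. For an odd real Schwartz function $g$ put
$$U=-\partial_yP_0g,\qquad T_k=-i(U+g'P_k),\qquad\tau_k(f)=\partial_yP_kf(0).$$
For an even weight $\omega\asymp\langle y\rangle^{-2}$ write $\|f\|^2=\frac12\int_{\mathbb R}|f|^2/\omega$. Let $\mathcal H$ be the Hilbert space of odd complex functions with this norm.

If $f\in\mathcal H$, then $\hat f\in H^1$ and $\hat f(0)=0$. Hardy's inequality gives
$$\||\xi|^{\beta-2}\hat f\|_2\le C\|f\|,\qquad\text{hence}\qquad\sup_k\|P_kf\|_2\le C\|f\|. \tag{8}$$
The symbol of $\partial_y(P_k-P_0)$ is bounded by $|\xi|^{\beta-1}\min(1,k^2/\xi^2)$, which has integral $C|k|^\beta$. Also $\|\hat f\|_\infty\le C\|f\|$, and $(P_k-P_0)f$ is odd. So for $|k|\le1$,
$$\|T_k-T_0\|+\|\tau_k-\tau_0\|\le C|k|. \tag{9}$$

Fix $\vartheta=10^{-6}$.

**Lemma 5.** *One can choose $\omega$, odd functions $g$ (real) and $\zeta_0$ with Fourier transforms in $C_c^\infty$ and $g'(0)=\zeta_0'(0)=0$, and constants $\kappa_0\in(0,1)$, $\tau_*\ne0$ and $\mu_0$ with $\operatorname{Re}\mu_0\ge1-\vartheta$, so that the following hold.*

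*(a) For all $k$ and all $f\in\mathcal H$, $|\operatorname{Re}\langle T_kf,f\rangle|\le(1+\vartheta)\|f\|^2$.*

*(b) Let $\kappa(s)\in[0,\kappa_0]$ be continuous, and let $\zeta'=T_{\kappa(s)}\zeta$, $\zeta(0)=\zeta_0$. There is a scalar function $\alpha(s)$ with $|\alpha(0)|\asymp1$ and*
$$\operatorname{Re}\frac{\alpha'}\alpha\ge1-\vartheta,\qquad\Big|\frac{\alpha'}\alpha-\mu_0\Big|\le CE,\qquad\Big|\frac{\tau_\kappa(\zeta)}\alpha-\tau_*\Big|\le CE^{15/16},$$
*where $E(s)=e^{-s/2}+\kappa(s)+\int_0^se^{-(s-s')/2}\kappa(s')\,ds'$.*

*Proof.* **Step 1: two fronts.** Let $G(y)=c_\beta|y|^{1-\beta}$ be the Riesz kernel if $\beta>1$, and $G(y)=-\pi^{-1}\log|y|$ if $\beta=1$. We have $P_k=c\int_0^\infty t^{-\beta/2}e^{-tk^2}e^{t\partial_y^2}dt$, and the Dirichlet heat kernel is positive. So on odd functions $P_k$ has a half-line kernel satisfying
$$0\le K_k(y,y')\le K_0(y,y')=G(y-y')-G(y+y').$$
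Put $y_2=1$. Since $G(0+)=\infty$, the intermediate value theorem gives $y_1\in(0,1)$ with
$$G(y_2-y_1)+G(y_2+y_1)=G(2y_1)+G(2y_2).$$
Set $\gamma=K_0(y_1,y_2)>0$ and $c_0=G(2y_2)-G(2y_1)$.

Let $b_i\ge0$ be smooth bumps of mass one supported within $h$ of $y_i$. On $y>0$ define
$$g(y)=\int_0^y(b_1-b_2),\qquad\omega=b_1+b_2+\varsigma\langle y\rangle^{-2}.$$
Below, $o(1)$ refers to taking $h$ small and then $\varsigma$ small. The odd extensions of $b_1,b_2$ are orthogonal in $\mathcal H$, and $1-o(1)\le\|b_i\|\le1$.

We have $U=-G*g'$. In $(U+g'P_0)b_i$ the self-interaction $b_i\,(G*b_i)$ cancels exactly. What remains is
$$(U+g'P_0)b_1=c_0b_1-\gamma b_2+o(1),\qquad(U+g'P_0)b_2=\gamma b_1+c_0b_2+o(1)$$
in $\mathcal H$. With $e_\pm=(b_1\pm ib_2)/\sqrt2$, this gives $T_0e_+=(\gamma-ic_0)e_++o(1)$.

Write $f=f_1+f_2+f_3$ on $y>0$, where $f_i=b_if/\omega$ for $i=1,2$. Then $\|\langle y\rangle f_3\|_2\le\sqrt\varsigma\|f\|$ and $\|f_1\|_2+\|f_2\|_2\le C_h\|f\|$. By Hardy's inequality and the symmetry of $P_k$, uniformly in $k$,
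$$\operatorname{Re}\langle T_kf,f\rangle=\operatorname{Im}\int_0^\infty P_kf\,\overline{(f_1-f_2)}=2\operatorname{Im}\int_0^\infty P_kf_2\,\overline{f_1}+o(1)\|f\|^2.$$
Since $\|f_1\|_{L^1}^2+\|f_2\|_{L^1}^2\le\|f\|^2$, this has modulus at most $(\gamma+o(1))\|f\|^2$. For $k=0$ it equals
$$\gamma\big(|\langle f,e_+\rangle|^2-|\langle f,e_-\rangle|^2\big)+o(1)\|f\|^2.$$

Divide $g$ and $c_0$ by $\gamma$, and let $e=e_+/\|e_+\|$. Then (a) holds with room to spare. Moreover, with $\epsilon$ as small as we wish, $T=T_0$ satisfies
$$\begin{gathered}\|(T-1+ic_0)e\|+\|(T^*-1-ic_0)e\|\le\epsilon,\\ \operatorname{Re}\langle Tw,w\rangle\le\epsilon\|w\|^2\quad\text{for }w\perp e.\end{gathered} \tag{10}$$
The same holds, with $2\epsilon$, for all $T$ close to $T_0$ in norm.

**Step 2: the dominant mode.** Write a solution of $\zeta'=T\zeta$ as $\zeta=\alpha(e+w)$ with $w\perp e$. Then
$$\alpha'/\alpha=m_T(w):=\langle T(e+w),e\rangle,\qquad w'=R_T(w):=(T-m_T(w))(e+w).$$
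On the unit ball of $e^\perp$, (10) gives $m_T=1-ic_0+O(\epsilon)$, $R_T(0)=O(\epsilon)$, and
$$\operatorname{Re}\langle R_T(w)-R_T(\tilde w),w-\tilde w\rangle\le-\tfrac12\|w-\tilde w\|^2.$$
So the ball is invariant, also when $T$ depends on $s$. For fixed $T$ there is a unique equilibrium $w_*=O(\epsilon)$ in the ball, and it depends continuously on $T$.

For $T=T_0$, the vector $f_*=e+w_*$ is an eigenvector, with eigenvalue $\mu_0=m_{T_0}(w_*)$. Thus
$$(\mu_0+iU)f_*=-ig'P_0f_*.$$
Here $|\mu_0+iU|\ge1/2$, and $P_0$ gains $2-\beta$ derivatives. Hence $f_*\in H^\infty$ and $\operatorname{supp}f_*\subset\operatorname{supp}g'$. Since $\|f\|_{L^1(0,\infty)}\le2\|f\|$,
$$\tau_0(f_*)=-2\int_0^\infty G'f_*=-\sqrt2\,\big(G'(y_1)+iG'(y_2)\big)+o(1)\ne0.$$

Now fix $h,\varsigma,\omega,e$. Replace $g$ by a close approximation in the Schwartz topology that is odd and real, with $\hat g\in C_c^\infty$ and $g'(0)=0$. By (8) the operators $T_k$ change little, uniformly in $k$. The eigenvector changes little in $\mathcal H$ and stays bounded in every $H^m$. Since $\tau_0$ is bounded on $H^2$, we still have $\tau_*:=\tau_0(f_*)\ne0$. Choose $\zeta_0$ of the required form close to $e$. Choose $\kappa_0$ by (9) so that (10) holds, with $2\epsilon$, for all $T_\kappa$ with $\kappa\le\kappa_0$.

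**Step 3: tracking.** The contraction and (9) give $\frac d{ds}\|w-w_*\|\le-\frac12\|w-w_*\|+C\kappa$. Thus $\|w-w_*\|\le CE$, which proves the claims about $\alpha$.

Since $U$ is real and $P_\kappa$ is smoothing, interpolation gives
$$\tfrac d{ds}\|\zeta\|_{H^m}\le C\|\zeta\|_{H^{m+\beta-2}}+C\|\zeta\|\le\tfrac14\|\zeta\|_{H^m}+C_m|\alpha|.$$
As $|\alpha|$ grows at rate at least $1/2$, we get $\|\zeta\|_{H^m}\le C_m|\alpha|$. Interpolating again, $\|\zeta/\alpha-f_*\|_{H^2}\le CE^{15/16}$. Together with (9), this proves (b). ∎

Fix these objects, and put $\mu=\mu_0+iU(0)$.

## 5. A cheap layer with a large effect

**Proposition 6.** *There are $b,C>0$ such that the following holds for all large $\lambda$. Put $L=\log\lambda$ and $\eta=\lambda^{-1/100}$. Let $\Gamma\ge1/2$ be continuous on $[0,1]$, let $\varepsilon>0$ and $t_0\in(0,1)$, and set*
$$z(t)=\varepsilon\lambda\int_t^1\Gamma^{\beta-2},\qquad\kappa(t)=\lambda/\Gamma(t)^2.$$
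*Assume:*

* *(H1) $\varepsilon\le2\lambda^{-1/4}$ and $\varepsilon\int_0^{t_0}\Gamma^\beta\le bL$;*
* *(H2) $19L\le z(t_0)\le42L$;*
* *(H3) $\kappa\le\kappa_0$ on $[t_0,1]$, and $\kappa\le L^{-4/3}$ wherever $z\le L^{1/6}$.*

*Then for every complex $c$ with $|c|\le1$ there is a layer over $\Gamma$ of cost at most $C\varepsilon$ such that*
$$\sup_{0\le t\le1}\big|\log J(t)-\eta\operatorname{Re}(ce^{-\mu z(t)})\big|\le C\eta L^{-5/4}. \tag{11}$$

*Proof.* We construct the layer on $[t_0,1]$ and then solve backward to time $0$.

**Step 1: the ansatz.** Put $S=z(t_0)$ and $s=S-z(t)$. Write $\Theta(t,y_1,y_2)=\varepsilon\Phi(s,x,y)$ with $(x,y)=(\lambda y_1,y_2)$. Then $(E_\Gamma)$ becomes
$$\partial_s\Phi+\{\mathcal A\Phi,\Phi\}=0,\qquad\mathcal A=(-\kappa^2\partial_x^2-\partial_y^2)^{(\beta-2)/2},\qquad0\le s\le S.$$
Let $\chi=\chi_0^2$, where $\chi_0$ is real and even, $|\chi_0|\le\chi_0(0)=1$, and $\hat\chi_0\in C_c^\infty(-\frac12,\frac12)$. Write $\chi_R=\chi(x/R)$ and $\ell=\eta^{-1/2}$. Take $\zeta,\alpha$ from Lemma 5(b). We seek $\Phi=\Phi^0+\Phi^1+f$ with $f(0)=0$, where
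$$\Phi^0=\chi_\lambda g(y),\qquad\Phi^1=\operatorname{Re}\big(\delta\chi_\ell e^{ix}\zeta(s,y)\big),\qquad\delta=\frac{i\mu c\eta e^{-iU(0)S}}{\tau_*\alpha(S)}.$$
Note that
$$|\delta|\le C\eta e^{-(1-\vartheta)S}\le C\lambda^{-18}. \tag{12}$$

Let $V=\nabla^\perp\mathcal A\Phi^0$. The linearized operator at $\Phi^0$ is $\mathcal L=\chi_\lambda\mathcal L^0+\mathcal L^1$, where
$$\mathcal L^0=-(U+g'\mathcal A)\partial_x,\qquad\mathcal L^1f=-\big(V-(\chi_\lambda U,0)\big)\cdot\nabla f+(\partial_x\chi_\lambda)\,g\,\partial_y\mathcal Af.$$
At horizontal frequency $k$, the operator $\mathcal L^0$ acts as $kT_{\kappa k}$. The equation for $f$ is
$$\partial_sf=\chi_\lambda\mathcal L^0f+\mathcal R, \tag{13}$$
$$\mathcal R=\mathcal L^1f-\{\mathcal A(\Phi^1+f),\Phi^1+f\}-V\cdot\nabla\Phi^0-(\partial_s-\mathcal L)\Phi^1.$$

**Step 2: the linear estimate.** From now on $\|\cdot\|$ also includes the $L^2$ norm in $x$. For a small constant $\nu$, and radii $0<\rho_1\le L^2$ and $0<\rho_2\le\nu$, define
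$$N(f)=\sum_{|\sigma|\le3}\ \sum_{m\in\mathbb N_0^2}\nu^{|\sigma|}\frac{\rho^m}{m!}\|\partial^{m+\sigma}f\|=:\sum_mc_m\|\partial^mf\|.$$
Then $\partial_{\rho_i}N(f)=N(\partial_if)$. Also $c_m\le2\nu\,c_{m-(0,1)}$ when $m_2\ge1$.

Let $f$ be odd and $h=\partial^mf$. If $m_2=0$, then (8) applies to $h$. If $m_2\ge1$, the inequality $|\xi|^{\beta-1}\le\epsilon|\xi|+C_\epsilon$ gives
$$\|\mathcal Ah\|_2\le\epsilon\|h\|+C_\epsilon\|\partial^{m-(0,1)}f\|\qquad\text{for every }\epsilon>0. \tag{14}$$
Write $N^\flat$ for the unweighted version of $N$. It follows that
$$N^\flat(\mathcal Af)\le CN(f),\qquad N^\flat(\nabla\mathcal Af)\le C\big(N(f)+N(\nabla f)\big), \tag{15}$$
with $C$ independent of $\nu$.

We have $|\partial_k[k(\kappa^2k^2+\xi^2)^{(\beta-2)/2}]|\le C|\xi|^{\beta-2}$. By (8),
$$k\mapsto kT_{\kappa k}\ \text{is Lipschitz in operator norm on }\mathcal H,\ \text{uniformly in }\kappa. \tag{16}$$
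So $[\chi_0(x/\lambda),\mathcal L^0]$ has norm $O(\lambda^{-1})$ on odd functions. For $m_2=0$, Lemma 5(a) applied to $\chi_0(x/\lambda)h$ now gives
$$\langle\chi_\lambda\mathcal L^0h,h\rangle\le\big((1+\vartheta)\|\partial_xh\|+C\lambda^{-1}\|h\|\big)\|h\|.$$
For $m_2\ge1$, integrate the transport term by parts in $x$ and use (14). This gives the same bound with the additional term $C\|\partial_x\partial^{m-(0,1)}f\|\,\|h\|$.

The coefficients $\chi_\lambda U$ and $\chi_\lambda g'$ are band-limited, with horizontal frequencies at most $\lambda^{-1}$. By (15), the Leibniz terms in which a derivative falls on them sum to at most $C(\nu+\rho_1/\lambda)N(\partial_xf)$. Fix $\nu$ small enough. Then for large $\lambda$ and fixed $\rho$, (13) implies
$$\tfrac d{ds}N(f)\le(1+2\vartheta)N(\partial_xf)+C\lambda^{-1}N(f)+N(\mathcal R). \tag{17}$$
The same computation in the variable $y$ alone gives
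$$\sum_n\frac{(2\nu)^n}{n!}\|\partial_y^n\zeta(s)\|\le Ce^{(1+2\vartheta)s}. \tag{18}$$

**Step 3: the nonlinear estimate.** Take
$$\rho_1=1+(1+3\vartheta)(S-s),\qquad\rho_2=\nu\Big(1-\frac s{2S}\Big).$$
The horizontal frequencies of $\Phi^1$ lie within $\ell^{-1}$ of $\pm1$. By (12), (18) and (H2),
$$N(\Phi^1)+N(\nabla\Phi^1)\le C\eta\,\ell^{1/2}e^{4\vartheta S}\le C\eta^{7/10}.$$
We estimate the four terms of $\mathcal R$.

* The symbol bound used for (9) gives $V-(\chi_\lambda U,0)=O(\lambda^{-1})$ in $L^\infty$. This field is band-limited in the same way as $\Phi^0$. Hence $N(\mathcal L^1f)\le C\lambda^{-1}(N(f)+N(\nabla f))$.
* For the same reason, $N(V\cdot\nabla\Phi^0)\le C\lambda^{-1/2}$.
* In $(\partial_s-\mathcal L)\Phi^1$, replacing $kT_{\kappa k}$ by $T_\kappa$ near $k=1$ leaves an error with a factor $\ell^{-1}$, by (16). Replacing $\chi_\lambda\chi_\ell$ by $\chi_\ell$ leaves an error with a factor $\ell/\lambda$. After these replacements only $\mathcal L^1\Phi^1$ remains. So $N((\partial_s-\mathcal L)\Phi^1)\le C\eta^{7/10}\ell^{-1}=C\eta^{6/5}$.
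* In two dimensions,
$$\|\langle y\rangle vw\|_{H^3}\le C\big(\|v\|_{H^3}\|\langle y\rangle w\|_{H^2}+\|v\|_{H^2}\|\langle y\rangle w\|_{H^3}\big).$$
With Leibniz' rule and (15), this gives $N(\{\mathcal Aq,q\})\le CN(q)(N(q)+N(\nabla q))$ for odd $q$.

So, as long as $N(f)\le\eta$,
$$N(\mathcal R)\le C\eta^{7/10}\big(N(f)+N(\nabla f)\big)+C\eta^{6/5}.$$
The decrease of the radii adds $-(1+3\vartheta)N(\partial_xf)-\frac\nu{2S}N(\partial_yf)$ to the right side of (17). This absorbs all derivative terms. Gronwall's inequality gives
$$N(f)\le CL\eta^{6/5}\qquad(0\le s\le S), \tag{19}$$
which closes the bootstrap.

To construct $f$ and justify these estimates, let $\Pi$ be the projection to horizontal frequencies $|k|\le R$, and solve
$$\partial_sf=\Pi\chi_\lambda\mathcal L^0f+\Pi e^{R^{-1}\partial_y^2}\mathcal R.$$
This is an ODE in the Banach space of odd $f=\Pi f$ with $\sum_n(2\nu)^n\|\partial_y^nf\|/n!<\infty$. Its solution continues while $N(f)$ is bounded, because $\Pi e^{R^{-1}\partial_y^2}$ maps the weighted $L^2$ space into that Banach space. The projection is orthogonal, the heat operator is uniformly bounded, and both commute with derivatives. So (19) holds uniformly in $R$. Letting $R\to\infty$ along a subsequence gives an odd $H^\infty$ solution satisfying (19).

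**Step 4: the stretch.** Follow the particle that is at the origin at $s=0$. On the axis, for $|x|\le CL$, the horizontal velocity is $-\partial_y\mathcal A\Phi=U(0)+O(\eta^{7/10})$. So the particle is at $x(s)=U(0)s+O(L\eta^{7/10})$. By (9), (19) and $|\delta\alpha(s)|\le C\eta$, the strain there is
$$-\partial_x\partial_y\mathcal A\Phi=-\operatorname{Re}\big(i\delta e^{iU(0)s}\tau_\kappa(\zeta(s))\big)+O(L\eta^{6/5}).$$
Put $z=S-s$. Lemma 5(b) gives $|\tau_\kappa(\zeta(s))|\le C|\alpha(S)|e^{-z/2}$ for all $s$. For $z\le\frac12L^{1/6}$, (H3) gives $E(s)\le CL^{-4/3}$. In that range,
$$\tau_\kappa(\zeta(s))=\alpha(S)e^{-\mu_0z}\big(\tau_*+O((1+z)L^{-5/4})\big).$$
Integrating in $s$ and inserting the value of $\delta$, the logarithmic stretch accumulated on $[t_0,t]$ is
$$\eta\operatorname{Re}(ce^{-\mu z(t)})+O(\eta L^{-5/4}).$$

**Step 5: back to time zero.** By (12), $\|\Theta(t_0)\|_{H^6}+\|\Theta(t_0)\|_W\le C_0\varepsilon$. Solve $(E_\Gamma)$ backward from $t_0$. As long as $\|\Theta\|_W\le2C_0\varepsilon$, estimate (4) and (H1) give
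$$\|\Theta\|_{H^6}\le C\varepsilon e^{CC_0bL}\le C\varepsilon\lambda^{1/200},$$
once $b$ is fixed small enough.

We also have $a(\xi)\le|\xi_1\xi_2|^{(\beta-2)/2}$. Taking the geometric mean with (2) gives
$$a(\xi)\le C\Gamma^{\beta/2}|\xi|^{(\beta-2)/2}|\xi_1\xi_2|^{(\beta-2)/4}.$$
By Cauchy–Schwarz, the velocity $v$ therefore satisfies $\|v\|_{C^1}\le C\Gamma^{\beta/2}\|\Theta\|_{H^6}$. By (H1),
$$\int_t^{t_0}\|v\|_{C^1}\le C\lambda^{1/200}(\varepsilon L)^{1/2}\le\lambda^{-1/9}. \tag{20}$$
Hence $\|\Theta(t)-\Theta(t_0)\|_2\le C\varepsilon\lambda^{-1/9+1/200}$. Interpolation with $H^6$ gives $\|\Theta(t)-\Theta(t_0)\|_{H^3}=o(\varepsilon)$. This closes the bootstrap down to $t=0$ and shows that $[\Theta(0)]\le C\varepsilon$.

Mark the initial position of our particle. The gradient of $\Theta$ vanishes along its path, because $g'(0)=\zeta_0'(0)=0$. On $[0,t_0]$, both $\log J$ and $e^{-\mu z}$ are $O(\lambda^{-1/9})$, by (20) and (H2). This proves (11). ∎

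## 6. One stage of the cascade

Put $p=2/(2-\beta)\ge2$.

**Definition.** A configuration is *$(\lambda,d)$-prepared* if there is $t_0\in(0,1)$ such that, with
$$L=\log\lambda,\qquad\Omega=\frac{20L}{\int_{t_0}^1\Gamma^{\beta-2}},\qquad\varepsilon=\frac\Omega\lambda,\qquad z(t)=\Omega\int_t^1\Gamma^{\beta-2},$$
the following hold:

* (P1) $\Gamma\ge e^{-d}$ on $[0,1]$;
* (P2) $\varepsilon\le\lambda^{-1/4}$ and $\varepsilon\int_0^{t_0}\Gamma^\beta\le bL/3$;
* (P3) $e^{3p}\lambda/\kappa_0\le\Gamma^2\le\lambda L^2$ on $[t_0,1]$;
* (P4) $\Gamma(1)^2\ge\lambda L^{7/5}$, and $|\log(\Gamma(t)/\Gamma(1))|\le d+z(t)L^{-1/5}$ wherever $z(t)\le L^{1/5}$.

**Proposition 7.** *Let $\lambda$ be large and $d\le1/2$. Every $(\lambda,d)$-prepared configuration is within $X$-distance $\lambda^{-1/5}$ of a $(\tilde\lambda,d+L^{-9/8})$-prepared configuration with $\tilde\lambda\ge e\lambda$. The new marked point and the support of the change can be taken arbitrarily close to the old marked point.*

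*Proof.* We fix a large constant $M$ in Step 4, and take $\lambda$ large depending on $M$. Constants $c,C$, and those implicit in $\asymp$, are independent of $M$. Constants $c_M,C_M$, and those in $O(\cdot)$, may depend on $M$.

**Step 1: a model map.** Choose a smooth $\bar\varphi$ on $[0,\infty)$ with $\bar\varphi(0)=0$ and
$$\bar\varphi'=1/M\ \text{ on }[0,M],\qquad 1/M\le\bar\varphi'\le1,\qquad\bar\varphi'=1\ \text{ on }[M+1,\infty).$$
The isotopy $(1-r)z+r\bar\varphi(z)$, $0\le r\le1$, is the flow of a field $-\int_0^z\bar h(r,z')\,dz'$. Here $\bar h$ is smooth and vanishes for large $z$.

The functions $\operatorname{Re}(ce^{-\mu az})$, with $c\in\mathbb C$ and $a\in[1,2]$, span a dense subspace of $e^{-z/2}C_0([0,\infty))$. Indeed, the Laplace transform of an annihilating measure vanishes on the segment $\mu[1,2]-\frac12$ in the right half-plane, so the measure is zero.

Approximate $\partial_z\bar h$ in this space, using a partition of unity in $r$, and integrate from infinity. We obtain a finite sum
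$$h(r,z)=\sum_i\operatorname{Re}\big(c_i(r)e^{-\mu a_iz}\big),\qquad a_i\in[1,2],\quad c_i\text{ smooth},$$
with $e^{z/2}(|h-\bar h|+|\partial_z(h-\bar h)|)$ uniformly as small as we wish.

Let $\varphi^r$ be the flow of $-\int_0^zh$. Put $\varphi=\varphi^1$ and $m=1/\varphi'(0)$. We have $\log(\varphi^r)'=-\int_0^rh(r',\varphi^{r'})\,dr'$. So a good enough approximation gives $M/2\le m\le2M$ and
$$\begin{aligned}
&\tfrac1{4m}\le(\varphi^r)'\le2,\quad|\varphi^r(z)-z|\le2M&&(z\ge0),\\
&|\log(m\varphi'(z))|\le z/M&&(z\le M),\\
&\varphi(z)\le z-2M/3&&(z\ge M),\\
&|\log(\varphi^r)'(z)|\le e^{-z/2}&&(z\ge M+1).
\end{aligned} \tag{21}$$
Set
$$l=\lceil\log_mL^{3/(2p)}\rceil,\qquad j=\lceil\log_mL^3\rceil,\qquad n=l+j=O(\log L).$$

**Step 2: realizing the model map $n$ times.** We construct configurations with stretches $\Gamma_0=\Gamma,\Gamma_1,\dots,\Gamma_n$. Keep $\lambda,\Omega,t_0$ fixed, and write $z_k(t)=\Omega\int_t^1\Gamma_k^{\beta-2}$. Define $\varphi_k$ by $z_{k+1}=\varphi_k(z_k)$. Then $\varphi_k(0)=0$ and $\varphi_k'(z_k)=(\Gamma_k/\Gamma_{k+1})^{2-\beta}$. We claim that we can arrange
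$$\log\varphi_k'=\log\varphi'+O(L^{-5/4}). \tag{22}$$

Given $\Gamma_k$, consider the following ODE in $C[0,1]$:
$$\partial_rw=h(r,Z[w]),\qquad Z[w](t)=\Omega\int_t^1\Gamma_k^{\beta-2}e^{-w},\qquad w|_{r=0}=0. \tag{23}$$
Here $w$ represents $(2-\beta)\log(\Gamma_{\rm current}/\Gamma_k)$. The right side is Lipschitz in $w$ with constant $\sup z|\partial_zh|$, because $|\log Z[w]-\log Z[\tilde w]|\le\|w-\tilde w\|_\infty$. Differentiating $Z$ gives $\partial_rZ=-\int_0^Zh$. Thus the solution satisfies
$$Z=\varphi^r(z_k),\qquad e^{-w}=(\varphi^r)'(z_k).$$

We implement Euler's scheme for (23), with step $\Delta r$ a small constant multiple of $\eta$. In each step, glue one layer for each index $i$, successively. This layer is given by Proposition 6 over the current stretch, with amplitude $a_i\varepsilon$ and
$$c=\frac{\Delta r\,c_i(r)}{(2-\beta)\eta}.$$
Use Lemma 3 with $\varrho\le\lambda^{-1}$, as small as desired. The error in one step is $O(\eta L^{-5/4})$. By Gronwall's inequality the scheme stays within $O(L^{-5/4})$ of the solution of (23). This proves (22), provided Proposition 6 applies throughout.

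We check this by induction along the scheme. By (21) and (22), for $z\le20L$,
$$z-3M\le\varphi_k(z)\le z-M/2\quad(z\ge M),\qquad\varphi_k(z)\le z/2\quad(z\le M). \tag{24}$$
In particular, an orbit visits $(M,M+1)$ at most once. Using (21) again, at every point of the construction we have:

* $\Gamma_{\rm current}^{2-\beta}\ge e^{-3}\Gamma^{2-\beta}$ and $z_{\rm current}=z+O(n)$ on $[t_0,1]$;
* $\log(\Gamma_{\rm current}/\Gamma)=O(nL^{-5/4})$ on $[0,t_0]$.

With (P1)–(P4), these give $\Gamma_{\rm current}\ge1/2$ and (H1)–(H3), as required.

We have used $O(n/\eta)$ layers, each of cost at most $C\lambda^{-1/4}$. The total change in $X$ is therefore at most $\lambda^{-1/5}$.

**Step 3: the new stretch.** Put $\tilde\Gamma=\Gamma_n$, and regard $z_k$ as a function of $z=z_0\in[0,20L]$. Then
$$\tilde\Gamma^{2-\beta}=\Gamma^{2-\beta}D(z),\qquad D=(dz_n/dz)^{-1}.$$
For $k<n$, let $I_k$ be the set of $z$ whose orbit first enters $[0,M]$ at step $k$. Let $I_n$ be the remaining set.

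By (24), the distortion bounds $z/M$ and $e^{-z/2}$ in (21) have bounded sums along each orbit. The errors in (22) sum to $o(1)$. So for $k<n$:

* $|I_k|\le CM$, and $D\ge cm^{n-k}$ on $I_k$;
* $D\le Cm^{n-k}$ on $I_k$, except on the subset where $z_{k-1}\in(M,M+1)$;
* that subset has length at most $C$, and $D\le Cm^{n-k+1}$ there.

The length bounds hold because $dz_{k-1}/dz\asymp1$ on $I_k$ for $k\ge1$. On these sets $z=O(n)$, so $\Gamma\asymp\Gamma(1)$ by (P4). On $I_n$ we have $D\le Cm$ and $\Gamma^2\le L\,\Gamma(1)^2$.

Define $\tilde t_0$ by $z_l(\tilde t_0)=M$. The interval $[\tilde t_0,1]$ corresponds to $I_0\cup\dots\cup I_l$. Thus
$$cm^{jp}\le\frac{\tilde\Gamma^2}{\Gamma(1)^2}\le Cm^{np}\ \text{ on }[\tilde t_0,1],\qquad\frac{\tilde\Gamma(1)^2}{\Gamma(1)^2}\asymp m^{np},\qquad z_n(\tilde t_0)\asymp Mm^{-j}. \tag{25}$$

Next, $\tilde\Gamma^\beta\,|dt|=\Omega^{-1}\Gamma^2D^{p-1}|dz|$. Also $\int_0^{t_0}\tilde\Gamma^\beta\le\Gamma(1)^2/\Omega$, by (P2) and (P4). Therefore
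$$\frac\Omega{\Gamma(1)^2}\int_0^{\tilde t_0}\tilde\Gamma^\beta\le C_ML^2+C\sum_{k=l+1}^{n-1}\big(Mm^{(n-k)(p-1)}+m^{(n-k+1)(p-1)}\big)\le Cm^{j(p-1)}. \tag{26}$$
The last step uses $M\le2m^{p-1}$ and $m^j\ge L^3$.

**Step 4: the new configuration is prepared.** Put
$$\tilde\lambda=c_*\Gamma(1)^2m^{jp}.$$
By (25), we can choose $c_*>0$ independent of $M$ so that the lower bound in (P3) holds. We have
$$c_*L^{7/5}m^{2j}\le\tilde\lambda/\lambda\le L^{O(1)}.$$
In particular $\tilde\lambda\ge e\lambda$ and $\tilde L\sim L$. Since $L^{3/2}\le m^{lp}\le C_ML^{3/2}$, (25) also gives the upper bound in (P3) and the first part of (P4). Property (P1), with $\tilde d=d+L^{-9/8}$, follows from Step 2.

By (25), $\tilde\Omega\asymp\Omega Lm^j/M$. Hence
$$\tilde\varepsilon/\varepsilon\le CLm^j\lambda/\tilde\lambda\le(\lambda/\tilde\lambda)^{1/4},$$
which is the first part of (P2). By (26),
$$\tilde\varepsilon\int_0^{\tilde t_0}\tilde\Gamma^\beta\le\frac{C\tilde L}{c_*M}.$$
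We fix $M$ so large that this is at most $b\tilde L/3$. This proves (P2).

Finally, for $z\le M$ the new variable $\tilde z=(\tilde\Omega/\Omega)z_n$ satisfies
$$\tilde z\ge c_MLm^{-l}z\ge c_ML^{1/4}z.$$
By monotonicity, $\tilde z\le\tilde L^{1/5}$ forces $z\le M$. There (21), (22), (24) and the old (P4) give
$$\Big|\log\frac{\tilde\Gamma(t)}{\tilde\Gamma(1)}\Big|\le d+Cz+O(nL^{-5/4})\le\tilde d+\tilde z\tilde L^{-1/5}.$$
This completes (P4). ∎

## 7. Proof of the theorem

**A first prepared configuration.** Take $\lambda$ large, and put
$$\Gamma_-^2=2e^{3p}\lambda/\kappa_0,\qquad\Gamma_+^2=\lambda L^{3/2}.$$
For small $t_0>0$ choose a smooth $\Gamma$ with $\Gamma'>0$ and
$$\Gamma(0)=1,\quad\Gamma(t_0)=\Gamma_-,\quad\Gamma(\tfrac13)=2\Gamma_-,\quad\Gamma(\tfrac23)=\Gamma_+,\quad\Gamma(1)=e^{1/10}\Gamma_+.$$
Then
$$\varepsilon\asymp L\lambda^{-\beta/2},\qquad\varepsilon\int_0^{t_0}\Gamma^\beta\le CLt_0,\qquad z(\tfrac23)\asymp L^{1-3(2-\beta)/4}\ge L^{1/4}.$$
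So (P1)–(P4) hold for $d=1/4$, with room to spare. They persist under small uniform perturbations of $\log\Gamma$. Lemma 4 therefore gives a $(\lambda_0,1/4)$-prepared configuration, with $\lambda_0$ as large as we wish.

**The iteration.** Choose $\lambda_0$ so large that also $\sum_{k\ge0}(\log\lambda_0+k)^{-9/8}\le1/4$. Then Proposition 7 can be applied indefinitely, with $d\le1/2$ throughout. It gives configurations $\theta_0^{(k)}$ with
$$\lambda_k\ge e^k\lambda_0,\qquad\|\theta_0^{(k+1)}-\theta_0^{(k)}\|_X\le\lambda_k^{-1/5},\qquad\Gamma^{(k)}(1)^2\ge\lambda_k.$$
The data converge in $X$ to some $\theta_0$. At stage $k$, keep the new marked point and the support of the change within $2^{-k}$ of the previous marked point. Then $\theta_0$ has compact support, and it is smooth away from the limit of the marked points.

**Blow-up.** By Proposition 2, $T_*>0$. Suppose that $T_*>1$. Then Proposition 2 gives $\theta^{(k)}\to\theta$ in $C([0,1];X)$. By (2),
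$$\tfrac12\log\lambda_k\le\log\Gamma^{(k)}(1)\le\int_0^1\|\nabla u^{(k)}\|_\infty\,dt\le C,$$
which contradicts $\lambda_k\to\infty$. Hence $T_*\le1$. The continuation criterion gives $\int_0^{T_*}\|\theta\|_W\,dt=\infty$. Since the local existence time depends only on the $X$-norm, $\|\theta(t)\|_X\to\infty$.

For $\beta=1$, the standard commutator estimate [19, Lemma 2.100] reads
$$\sum_j2^{2j}\|[u\cdot\nabla,\Delta_j]\theta\|_2\le C\big(\|\nabla u\|_\infty\|\theta\|_{B^2_{2,1}}+\|\nabla\theta\|_\infty\|\nabla u\|_{B^1_{2,1}}\big).$$
It gives $\|\theta(t)\|_X\le C\|\theta_0\|_X\exp\big(C\int_0^t(\|\nabla u\|_\infty+\|\nabla\theta\|_\infty)\big)$. Also $\|\nabla\theta(t)\|_\infty\le\|\nabla\theta_0\|_\infty\exp\int_0^t\|\nabla u\|_\infty$. If $\int_0^{T_*}\|\nabla u\|_\infty\,dt$ were finite, then $\|\theta\|_X$ would stay bounded. So the integral diverges. ∎
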